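\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}

\newcommand\GG{\mathbb{G}}
\newcommand\KK{\mathbb{K}}
\newcommand\bG{\mathbf{G}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cW{\mathcal{W}}
\newcommand\frg{\mathfrak{g}}
\newcommand\frb{\mathfrak{b}}
\newcommand\frW{\mathfrak{W}}
\newcommand\Om{\Omega}
\newcommand\ka{\kappa}
\newcommand\ep{\varepsilon}
\newcommand\ph{\varphi}
\newcommand\ot{\otimes}
\newcommand\ov{\overline}
\newcommand\sep{\mathrm{sep}}
\newcommand\ad{\mathrm{ad}}
\newcommand\Sht{\mathrm{Sht}}
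\newcommand\Gr{\mathrm{Gr}}
\newcommand\GL{\mathrm{GL}}
\newcommand\Fr{\mathrm{Fr}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\hgt}{ht}

\title{Unlikely intersections of special cycles for Shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue of the Zilber--Pink conjecture on the generic fiber of the moduli of $G$-Shtukas, for any reductive group $G$ each of whose simple factors carries at least two legs, under mild conditions on the characteristic: in a Hodge generic subvariety, the atypical intersections with special cycles are not Zariski dense. For Shtukas with simple zeros and poles attached to a division algebra, we deduce that every subvariety has only finitely many maximal atypical subvarieties. The main tool is an Ax--Schanuel theorem in which the legs move.
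\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $G$ be a reductive group over the function field of a curve $X$ over $\mathbb F_q$. A reductive subgroup $H$ gives a map from the moduli of $H$-Shtukas to the moduli $\Sht$ of $G$-Shtukas. Breutmann \cite{Br} and Yun \cite{Y} showed that this map is finite and unramified. Its image is therefore closed, and is called a special cycle. The Heegner--Drinfeld cycles of \cite{YZ} and the Gan--Gross--Prasad cycles are examples.

This theorem concerns one cycle at a time. There are infinitely many special cycles, and one would like to know how they meet a fixed subvariety $V\subset\Sht$. Call a component of the intersection of $V$ with a special cycle \emph{atypical} if its dimension is larger than expected. For Shimura varieties, the conjecture of Zilber \cite{Z} and Pink \cite{P2} predicts that the atypical components are not Zariski dense in $V$ when $V$ is Hodge generic. Here is some of what is known.
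\begin{enumerate}
\item For Shimura varieties, the Andr\'e--Oort conjecture is a theorem \cite{PST}. Atypical components of positive period dimension are controlled by the Ax--Schanuel theorem \cite{MPT,DR,BKU}. Isolated atypical points require arithmetic estimates, which are available only in special cases. The corresponding conjecture for abelian varieties is proved in the preprint \cite{OA}.
\item Over function fields, there are Andr\'e--Oort theorems for Drinfeld modular varieties \cite{Breu,Hu,BNS1}, a result on curves in products of Carlitz modules \cite{BM}, and an Ax--Schanuel theorem for the Drinfeld $j$-function \cite{BNS2}. As with Shimura varieties, only one leg varies in these settings.
\end{enumerate}

\subsection{Results and proof outline}
We prove the Zilber--Pink statement for Shtukas with at least two generic legs on each simple factor (Theorem \ref{th:main}). The group, the level and the dimension of $V$ are arbitrary, subject to mild conditions on the characteristic, and isolated atypical points are included. For division algebras we obtain the full finiteness statement, with no hypothesis on $V$ (Theorem \ref{th:D}). We do not treat the case of one leg, nor subvarieties with non-reductive monodromy, which are the analogue of the mixed case.

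The proof uses neither point counting nor lower bounds for Galois orbits. An isolated point of the generic fiber spreads out to an $r$-dimensional family over $\mathbb F_q$, where $r$ is the number of legs. Along this family, the period at the $i$th leg lies in a special subvariety that depends only on the $i$th leg. For $r=1$ this is no constraint. For $r\ge2$ it is an overdetermined system of differential equations.

The argument has three parts. In \S\ref{s:mon} we show that the monodromy is dense in all jet groups of $G$, and we transfer this from a closed point of $X$ to the legs. The transfer runs Frobenius backwards, in the spirit of Anderson--Brownawell--Papanikolas \cite{ABP}. The jets are the prolongations of Maurischat \cite{Ma}.

In \S\ref{s:AS} we first prove an Ax--Schanuel theorem with fixed legs. This adapts to characteristic $p$ the method of Ax \cite{Ax} and of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}, with a formal group in place of a Lie algebra. Related results on formal maps in characteristic $p$ are in \cite{Ko,EC,GF}. We then prove a version in which all legs move (Theorem \ref{th:moving}). This is the main new ingredient.

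In \S\ref{s:proofs} we apply these theorems to a limit of atypical intersections. Points that are highly inseparable over the legs produce, in the limit, an arc along which the legs are fixed. For this reason no separability assumption is needed.

\section{Definitions and statements}
Let $X$ be a geometrically connected smooth projective curve over $k=\mathbb F_q$, with function field $F$ of characteristic $p$. Let $\cG$ be a smooth affine group scheme over $X$ with connected fibers and reductive generic fiber $G$. Write $G^{\ad}=\prod_jG_j$, where $G_j$ is the Weil restriction of an absolutely simple group over a finite separable extension $F_j/F$. We call the $G_j$ the \emph{factors} of $G$. Fix a closed point $v$ of $X$ and a uniformizer $t\in F$ at $v$.

\subsection{Shtukas with generic legs}
Let $\ka$ be an algebraic closure of $k(X^r)$. The projections give embeddings $x_1,\dots,x_r:F\to\ka$, the \emph{legs}. Put $t_i=x_i(t)$. Choose a finite separable extension $\widetilde F/F$ splitting $G$, and extend each $x_i$ to $\widetilde F$. Let $\ka_0\subset\ka$ be a finite extension of $k(X^r)$ containing all $x_i(\widetilde F)$. We enlarge $\ka_0$ whenever needed.

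For a $\ka_0$-algebra $R$, the completion of $X_R$ along $x_i$ has coordinate ring $R[[z]]$ with $z=t-t_i$. By Hensel's lemma this is an $\widetilde F$-algebra, so $G$ becomes a constant split group over it. Let $L_m^+G$ be the group of points with values in $R[z]/z^m$. Fix coweights $\mu=(\mu_1,\dots,\mu_r)$. Let $\Gr^{\mu_i}$ be the $G[[z]]$-orbit of $z^{\mu_i}$ in the affine Grassmannian, and put $\Gr^\mu=\prod_i\Gr^{\mu_i}$. This variety depends only on $G^{\ad}$.

For a torsor $\cE$ on $X_R$, write $\cE^{(n)}=(\mathrm{id}_X\times\Fr_R^n)^*\cE$. A \emph{Shtuka of type $\mu$} over $R$ is a $\cG$-torsor $\cE$ with an isomorphism $\ph:\cE^{(1)}\dashrightarrow\cE$ away from the legs, such that at $x_i$ the torsor $\cE$ is in position $\Gr^{\mu_i}$ relative to $\cE^{(1)}$. These form a smooth Deligne--Mumford stack of dimension $\dim\Gr^\mu$ over $\ka_0$; see \cite{Var,AH}. We write $\Sht=\Sht^\mu_\cG$ for its base change to $\ka$. A \emph{subvariety} of $\Sht$ is an integral locally closed substack of finite type.

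\subsection{Special cycles}
Let $O$ be a homogeneous space for $G$ over $F$ whose geometric stabilizer is smooth with reductive identity component $H$. It need not have an $F$-point. Since $O$ is affine, it is a nonzero closed orbit in the generic fiber of a representation $\cW$ of $\cG$. Let $\Sht(\cW,O)$ classify Shtukas together with a section $\sigma$ of $\cW_\cE$ that takes values in the closure of $O$ and satisfies $\ph(\sigma^{(1)})=\sigma$. By \cite[Proposition 4.2]{Y}, the map
\begin{equation}\label{eq:forget}
\Sht(\cW,O)\to\Sht,
\end{equation}
which is defined over $\ka_0$, is finite and unramified. A \emph{special cycle with group $H$} is the image of an irreducible component of some $\Sht(\cW,O)$. Taking $O=G/H$ and varying $\cW$ gives the cycles of \cite{Br,Y} and their Hecke translates.

Let $V\subset\Sht$ be a subvariety. A closed subvariety $Y\subset V$ is \emph{atypical} if it lies in a special cycle $S$ with
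\[
\dim Y>\dim V+\dim S-\dim\Sht.
\]

\subsection{Monodromy}
For a field $L\supset k$, put $F_L=\Frac(F\ot_kL)$ and $\tau=\mathrm{id}\ot\Fr$. A \emph{$\tau$-module} over $L$ is a finite-dimensional $F_L$-vector space $N$ with an isomorphism $\tau^*N\cong N$. It is \emph{\'etale at $v$} if this isomorphism comes from an isomorphism of lattices at $v$. Then the $\tau$-invariants of $N\ot(F_v\widehat\ot L^{\sep})$ form a representation $V_v(N)$ of $\Gal_L$ over $F_v$, of the same dimension as $N$.

We use the following theorem of Taguchi and Tamagawa \cite{Tag,Tam}. A detailed proof is in \cite{St}, where these objects are called restricted bold modules.

\begin{theorem}[Taguchi, Tamagawa]\label{th:Tate}
Let $L$ be finitely generated over $k$, and let $N,N'$ be $\tau$-modules over $L$ that are \'etale at $v$. Then
\[
\Hom(N,N')\ot_FF_v=\Hom_{\Gal_L}(V_v(N),V_v(N')).
\]
If $N$ is semisimple, so is $V_v(N)$.
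\end{theorem}

Let $V\subset\Sht$ be a subvariety, and let $L$ be the function field of a model over $\ka_0$ of an irreducible \'etale chart of $V$. By Lang's theorem, the Shtuka over $L$ has a $\ph$-invariant section over $\cO_v\widehat\ot L^{\sep}$. This gives a homomorphism $\rho:\Gal_L\to G(F_v)$. Let $H_V$ be the identity component of the Zariski closure of its image. We call $V$ \emph{Hodge generic} if $H_V$ surjects onto $G^{\ad}_{F_v}$.

\subsection{Hypotheses}\label{ss:hyp}
We assume the following throughout.
\begin{itemize}
\item[(H1)] For each factor $G_j$, at least two of the $\mu_i$ have nontrivial image in $G_j$.
\item[(H2)] Each geometric simple factor of $G^{\ad}$ has irreducible adjoint representation.
\item[(H3)] $\langle\alpha,\mu_i\rangle<p$ for all roots $\alpha$ and all $i$.
\end{itemize}
Condition (H2) holds for type $A_{n-1}$ when $p\nmid n$, and for all other types when $p\ge5$. Condition (H3) holds for all minuscule coweights.

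If $H_V$ is reductive, then $V$ is Hodge generic exactly when it lies in no special cycle of positive codimension; see Lemma \ref{l:closure}.

\begin{theorem}\label{th:main}
Let $V\subset\Sht$ be a Hodge generic subvariety. Then the union of the atypical subvarieties of $V$ is not Zariski dense in $V$.
\end{theorem}

The \emph{Hecke orbit} of a point $y\in\Sht(\ka)$ consists of the Shtukas that become isomorphic to $y$ at the generic point of $X_\ka$.

\begin{cor}\label{c:main}
\begin{enumerate}
\item A Hodge generic curve in $\Sht$ has only finitely many points that lie on special cycles of codimension at least two.
\item Suppose $G$ has one factor and $y\in\Sht(\ka)$ is Hodge generic. Then the Hecke orbit of $y$ meets each subvariety of positive codimension in a finite set.
\end{enumerate}
\end{cor}

\subsection{Division algebras}
The \emph{defect} $\df(Y)$ of a subvariety $Y$ is the minimum of $\dim S-\dim Y$ over all special cycles $S\supset Y$. Thus $Y\subset V$ is atypical if and only if $\df(Y)<\dim\Sht-\dim V$.

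\begin{theorem}\label{th:D}
Let $\cG=\cD^\times$, where $\cD$ is a maximal order in a central division algebra $D$ over $F$ of degree $n$ prime to $p$. Let $r\ge2$, and let each $\mu_i$ be $(1,0,\dots,0)$ or $(0,\dots,0,-1)$. Then for every subvariety $V\subset\Sht$ and every integer $c$, there are only finitely many maximal elements among the closed subvarieties of $V$ of defect at most $c$.
\end{theorem}

In particular $V$ has finitely many maximal atypical subvarieties, whether atypicality is measured in $\Sht$ or in a smallest special cycle containing $V$. The case $c=0$ is the Andr\'e--Oort statement.

\section{Frames and periods}

\begin{lemma}\label{l:reg}
Let $\Om\supset k$ be algebraically closed and let $U\subset X$ be dense open. Let $\cN$ be a vector bundle on $U_\Om$ with a generic isomorphism $\ph:\cN^{(1)}\dashrightarrow\cN$, and let $\sigma$ be a rational section with $\ph(\sigma^{(1)})=\sigma$. Let $x\in X(\Om)$ lie over the generic point of $X$, and suppose $\ph$ is an isomorphism at $\Fr^n(x)$ for all integers $n\neq0$. Then $\sigma$ and $\sigma^{(1)}$ are regular at every $\Fr^n(x)$.
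\end{lemma}
\begin{proof}
Assume $\sigma\ne0$, and let $o_n$ be its order at $\Fr^n(x)$. The order of $\sigma^{(1)}$ there is $o_{n-1}$. Hence $o_n=o_{n-1}$ for $n\ne0$. Since almost all $o_n$ vanish, they all do.
\end{proof}

\subsection{Transport}
Let $\cE$ be a Shtuka over a $\ka_0$-algebra $R$. A \emph{frame} at $x_i$ is a section of $\cE^{(1)}$ over $R[[z]]$. For $n\ge1$ the points $\Fr^n(x_j)$ are disjoint from $x_i$, so near $x_i$ we have isomorphisms
\[
\psi_n=\ph^{(1)}\circ\dots\circ\ph^{(n-1)}:\cE^{(n)}\to\cE^{(1)}.
\]
Let $f,f':R\to R'$ be $k$-algebra maps that agree modulo a nilpotent ideal. They need not agree on $\ka_0$. The legs $f(x_i)$ and $f'(x_i)$ have the same formal neighborhood, and $f^*\cE^{(n)}=f'^*\cE^{(n)}$ for large $n$. Conjugating by $\psi_n$ identifies $f^*\cE^{(1)}$ with $f'^*\cE^{(1)}$ on this neighborhood. We call this identification \emph{transport}. It is independent of $n$, transitive, and compatible with base change in $R'$. It preserves $\sigma^{(1)}$ for every $\ph$-invariant section $\sigma$ of an associated bundle, because $\sigma^{(1)}=\psi_n(\sigma^{(n)})$.

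Now let $R$ be a complete Noetherian local algebra over an algebraically closed field $\Om$, with residue field $\Om$. The map $\ka_0\to R$ is arbitrary. A frame at the closed point extends by transport to a frame $w_i$ over $R$, which we call \emph{horizontal}. If $f,f'$ are local $\Om$-algebra maps to another such ring, then transport takes $f^*w_i$ to $f'^*w_i$, by transitivity. The position of $\cE$ relative to horizontal frames $w=(w_i)$ is a point
\[
\xi=(\xi_i)\in\Gr^\mu(R),
\]
called the \emph{period}. The next lemma is the usual local model; compare \cite{Var}.

\begin{lemma}\label{l:local}
The period identifies the formal neighborhood of an $\Om$-point of $\Sht_\Om$ with the formal neighborhood of a point of $\Gr^\mu_\Om$.
\end{lemma}
\begin{proof}
Let $R\to R_0$ be a square-zero extension of Artinian local $\Om$-algebras. The Frobenius of $R$ factors through $R_0$. So a Shtuka over $R_0$ determines $\cE^{(1)}$ over $R$, together with its horizontal frames. By Beauville--Laszlo gluing, lifting the Shtuka is the same as lifting the modifications at the legs.
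\end{proof}

\begin{lemma}\label{l:special}
Let $R$ be as above and a domain, and let $a_i\in\Om$ be the residue of $t_i$. Let $(\cE,\sigma)$ be an $R$-point of the $\ka_0$-model of $\Sht(\cW,O)$.
\begin{enumerate}
\item There are horizontal frames and conjugates $H_i$ of $H$ over $F^{\sep}$, each with a maximal torus containing $\mu_i$, such that
\begin{equation}\label{eq:cell}
\xi_i=\prod_\alpha U_\alpha(c_\alpha)\cdot z^{\mu_i},\qquad c_\alpha\in R[z],\quad \deg c_\alpha<\langle\alpha,\mu_i\rangle .
\end{equation}
Here $\alpha$ runs over the roots of $H_i$ with $\langle\alpha,\mu_i\rangle>0$, the $U_\alpha$ are root homomorphisms, and $F^{\sep}$ is embedded in $\Om[[t-a_i]]\subset R[[z]]$.
\item If the closed point is a $\ka$-point of $\Sht(\cW,O)$, then each irreducible component through it has dimension $\sum_i\sum_\alpha\langle\alpha,\mu_i\rangle$, the total number of coefficients of the $c_\alpha$.
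\end{enumerate}
\end{lemma}
\begin{proof}
(1) Fix $o\in O(F^{\sep})$, and let $H$ be the identity component of its stabilizer. The orbit map $G\to O$ is smooth, so there is a frame at the closed point in which $\sigma^{(1)}=o$. The same equality then holds in the horizontal frame over $R$. Likewise $\cE$ has a trivialization over $R[[z]]$ in which $\sigma=o$. The two trivializations differ by an $R((z))$-point of the stabilizer. As $R((z))$ is a domain, we may arrange that this point lies in $H$. So $\xi_i$ is an $R$-point of the affine Grassmannian of $H$.

Let $\lambda_0\le\lambda$ be the dominant coweights of $H$ giving its positions at the closed and generic points. Both are conjugate to $\mu_i$ in $G$, so they have the same length for a Weyl invariant Euclidean norm. Hence $\lambda_0=\lambda$, and $\xi_i\in\Gr_H^\lambda(R)$. Changing the frame by $H(\Om[[t-a_i]])$, we may assume that the closed point maps to $z^\lambda$. Changing $o$ and the frame by $G(F^{\sep})$, we may assume $\lambda=\mu_i$. Then $\xi_i$ lies in the big cell of $\Gr_H^\lambda$, on which the coefficients of the $c_\alpha$ are coordinates.

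(2) The choices in (1) depend only on the closed point. Since \eqref{eq:forget} is unramified, Lemma \ref{l:local} embeds the formal neighborhood of this point in that of $\Gr^\mu$. By (1) it is supported on $\prod_i\Gr_{H_i}^{\mu_i}$. Conversely, $\sigma$ extends over any deformation whose period lies in this product. Indeed, across a square-zero extension $\sigma^{(1)}$ lifts canonically and equals $o$ in the horizontal frame, so $\ph(\sigma^{(1)})$ is regular at the legs and gives the required lift.
\end{proof}

\begin{lemma}\label{l:closure}
If $V$ lies in a special cycle with group $H$, then $H_V$ is geometrically conjugate to a subgroup of $H$. If $H_V$ is reductive, then $V$ lies in a special cycle whose group is geometrically conjugate to $H_V$, and this cycle has positive codimension unless $V$ is Hodge generic.
\end{lemma}
\begin{proof}
A section $\sigma$ gives a point of $O(F_v)$ fixed by an open subgroup of $\Gal_L$. This proves the first claim.

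Suppose $H_V$ is reductive, and enlarge $L$ so that $\rho$ lands in $H_V$. Choose a finite-dimensional subrepresentation $W\subset F[G]$ whose $H_V$-invariants over $F_v$ generate the coordinate ring of the affine variety $G_{F_v}/H_V$. As in \cite[Lemma 3.3]{Y}, a basis of these invariants is a point of some $W^l_{F_v}$ with closed orbit and stabilizer $H_V$. By Theorem \ref{th:Tate} we may choose the basis to come from a $\ph$-invariant rational section $\sigma$ of $W^l_\cE$. The orbit $O$ of $\sigma$ is then stable under $\tau$, hence is defined over $F$. By Lemma \ref{l:reg}, the poles of $\sigma$ lie over closed points of $X$. So $(\cE,\sigma)$ is a point of $\Sht(\cW,O)$ for a suitable lattice $\cW$.

If the resulting cycle has codimension zero, then by Lemma \ref{l:special}(2) the group $H_i$ contains all root groups of $G$ on which $\mu_i$ is nontrivial. So the corresponding geometric simple factors of the derived group act trivially on $O$. The set of simple factors acting trivially is Galois stable, so by (H1) it contains all of them.
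\end{proof}

\section{Monodromy in jet groups}\label{s:mon}

\subsection{Germs}
In this section and the next, $L$ is the field attached to a Hodge generic subvariety. We replace $G$ by a product of some of its factors, and $\cE$ by the induced torsor over a dense open subset of $X$. Frames and periods refer to this new group.

A \emph{germ} is a $k$-algebra map $L\to\Om[[s_1,\dots,s_d]]$, with $\Om$ algebraically closed, together with horizontal frames $w$. Let $M=\Frac\Om[[s_1,\dots,s_d]]$. The elements of $M$ fixed by the Taylor map $f(s)\mapsto f(s+\ep)$ are exactly those of $\Om$. The leg $x_i$ is \emph{constant} if $t_i\in\Om$. The germ \emph{moves} the factor $G_j$ if one of the following holds:
\begin{itemize}
\item[(a)] some nonconstant leg $x_l$ has $\mu_l$ nontrivial in $G_j$;
\item[(b)] all legs are constant, and the $G_j$-component of $\xi$ is not an $\Om$-point.
\end{itemize}
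For the rest of this section, fix a germ that moves every factor, a nonempty set $I$ of constant legs, an integer $m\ge1$, and a field $L\subset K\subset M$ finitely generated over $\Om$.

\begin{prop}\label{p:dense}
Let $\KK$ be an algebraically closed field with $k$-embeddings $\iota_i:F_v\to\KK$ for $i\in I$, such that the $\iota_i(t)$ are algebraically independent. Compose these with the Taylor map $F_v\to F_v[z]/z^m$, $t\mapsto t+z$. Then
\[
\Gal_K\xrightarrow{\ \rho\ }G(F_v)\to\Pi:=\prod_{i\in I}G(\KK[z]/z^m)
\]
has Zariski dense image.
\end{prop}
\begin{proof}
We may assume $m\ge2$. Write $\Pi=\prod_\nu\Pi_\nu$ with $\Pi_\nu=G_\nu(\KK[z]/z^m)$, where $\nu$ runs over pairs consisting of a leg in $I$ and a geometric simple factor. Let $\frg_\nu=\Lie G_\nu$. The group $G_\nu(\KK)$ is simple, and the layers of the congruence filtration of $\Pi_\nu$ are copies of the irreducible module $\frg_\nu$. Taking commutators with these layers shows:
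\begin{equation}\label{eq:normal}
\text{a normal subgroup of $\Pi_\nu$ with nontrivial image in $G_\nu$ equals $\Pi_\nu$.}
\end{equation}

Choose a finitely generated field $\Om_0\subset\Om$ and a finitely generated regular extension $K_0/\Om_0$ containing $L$, with $K=\Frac(K_0\ot_{\Om_0}\Om)$. Let $\Gamma$ be the Zariski closure of the image of $\Gal_{K_0}$ in $\Pi$. We first prove $\Gamma=\Pi$.

\emph{Step 1: $\Gamma$ surjects onto $G_\nu\times G_{\nu'}$ for $\nu\ne\nu'$.} If both belong to the same leg, this is Hodge genericity. Suppose they belong to legs $i\ne i'$ and the image is proper. By Goursat's lemma both projections from the image are isogenies. So for each element of the image, its eigenvalues on $\frg_\nu$ are algebraic over its eigenvalues on $\frg_{\nu'}$.

Consider the Frobenius element at a closed point of a model of $K_0$. Its characteristic polynomial on $\Lie G$ has coefficients in $F$, since up to inversion it is a power of $\tau$ acting on a $\tau$-module over a finite field. Its eigenvalues on $\frg_\nu$ are therefore algebraic over both $\iota_i(F)$ and $\iota_{i'}(F)$, so they lie in $\ov k$. The trace on $\frg_\nu$ is a continuous function on $\Gal_{K_0}$ with values in a local field. By the Chebotarev theorem it takes only finitely many values. This contradicts Zariski density in $G_\nu$.

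\emph{Step 2: $\Gamma$ surjects onto $\Pi_\nu$.} Since $[\frg_\nu,\frg_\nu]=\frg_\nu$, it suffices to treat $m=2$. If the image is proper, then its intersection with $\frg_\nu$ is finite by (H2). Its identity component is then semisimple and acts irreducibly on $\frg_\nu$. An irreducible representation of a connected reductive group has no nonsplit self-extension \cite[II.2.12]{Ja}. Hence the map $\frg_\nu[z]/z^2\to\frg_\nu$ splits equivariantly for an open subgroup of $\Gal_{K_0}$.

Let $\nu$ lie over the factor $G_j$ and the place $v'\mid v$ of $F_j$. Consider the $\tau$-modules with $F_j$-action
\[
N=(\Lie G_j)_\cE,\qquad N'=N\ot_{F,\ t\mapsto t+z}F[z]/z^2 .
\]
We have just shown that $N'\to N$ splits on the $v'$-components of $V_v$, over a finite extension of $K_0$. Apply Theorem \ref{th:Tate} to $F_j$-linear maps and take $v'$-components. It follows that $N'\to N$ itself splits. A splitting is a connection $\nabla$ on $N$ along $d/dt$ that commutes with $\ph$.

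Let $x_l$ be a leg with $\mu_l$ nontrivial in $G_j$. By Lemma \ref{l:reg}, $\nabla$ preserves the two lattices at $x_l$ given by $\cE^{(1)}$ and $\cE$. These have bases $e_h$ and $z^{n_h}e_h$, where the $n_h$ are the weights of $\mu_l$. The coefficient of $z^{n_h}e_h$ in $\nabla(z^{n_h}e_h)$ has residue $n_h$. So $p$ divides every $n_h$, contrary to (H3).

\emph{Step 3: $\Gamma=\Pi$.} By \eqref{eq:normal}, $\Pi_\nu$ is perfect and $G_\nu(\KK)$ is a quotient of each of its nontrivial quotients. Steps 1 and 2 and Goursat's lemma show that $\Gamma$ surjects onto each $\Pi_\nu\times\Pi_{\nu'}$. A subgroup of a finite product of perfect groups that surjects onto all pairs is the whole product, as one sees from iterated commutators.

\emph{Step 4: the image of $\Gal_K$.} This image is normal in that of $\Gal_{K_0}$, so its closure is normal in $\Pi$. By \eqref{eq:normal} it suffices to show that it is nontrivial in each $G_\nu$. Suppose it is trivial in $G_\nu$, and keep the notation of Step 2.

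After a finite extension of $\Om_0$, we can specialize $\cE$ at an $\Om_0$-point of a smooth model of $K_0/\Om_0$ on which the legs avoid $v$. Let $N_0$ be the resulting specialization of $N$, pulled back to $K_0$. The action on the $v'$-component of $V_v(N)$ factors through $\Gal_{\Om_0}$, so it agrees with the one for $N_0$. Theorem \ref{th:Tate} now gives an $F_j$-linear map $N_0\to N$ that is bijective on $v'$-components. It is an isomorphism, because a nonzero $\tau$-module with $F_j$-action is free over $F_j\ot_FF_{K_0}$ and so has nonzero $v'$-component.

In case (a), the Frobenius orbit of $x_l$ contains no leg of $N_0$. By Lemma \ref{l:reg}, the isomorphism identifies both lattices of $N$ at $x_l$ with the single lattice of $N_0$. This is impossible since $\mu_l$ is nontrivial. In case (b), $N$ and $N_0$ have the same legs, and Lemma \ref{l:reg} identifies their pairs of lattices at each leg. Transport along $\Om$-linear maps is trivial for $N_0$, so it preserves the lattices of $N$ given by $\cE$. The $G_j$-component of $\xi$ is then fixed by the Taylor map, which contradicts (b).
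\end{proof}

\begin{prop}\label{p:noreduction}
Let $\GG=\prod_{i\in I}L_m^+G$ over $\Om$, and assume the frames $w=(w_i)_{i\in I}$ modulo $z^m$ are defined over $K$. Let $\GG'\subset\GG$ be a closed subgroup. Suppose that for every $n$, transport between the two maps $K\to K\ot_{K^{q^n}}K$ preserves the coset $w\GG'$. Then $\GG'=\GG$.
\end{prop}
\begin{proof}
The hypothesis and the conclusion of Proposition \ref{p:dense} both persist under finite extensions of $K$. By Steinberg's theorem we may thus assume that $\cE$ is trivial over $F_K$, so that $\ph$ is an element $\Phi\in G(F_K)$.

Let $\bG$ be the group over $k(X^I)$ with $\bG(R)=\prod_{i\in I}G(R[z]/z^m)$, where $F$ maps to the $i$th ring by Taylor expansion at the $i$th coordinate. The legs give a point $a\in X^I(\Om)$ over the generic point, and $\GG$ is the fiber of $\bG$ at $a$. Suppose $\GG'\neq\GG$. By Chevalley's theorem, some line $\ell$ in a representation of $\GG$ is stable under $\GG'$ but not under $\GG$. Embedding this representation in copies of the regular one, we may assume it comes from a representation $\bG\to\GL_h$. Through Taylor expansion, $\Phi$ becomes an $h\times h$ matrix of rational functions on $X^I_K$.

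\emph{Step 1: lines of bounded height.} Put $a_n=\Fr^{-n}(a)\in X^I(\Om)$. For large $n$, the trivialization of $\cE$ and the matrices $\Phi^{\pm1}$ are regular at $a_n$. We consider only such $n$. By hypothesis and flat descent, the line $\psi_n^{-1}(w\ell)\subset K^h$ is defined over $K^{q^n}$. Let $\ell_n\subset K^h$ be its coordinatewise $q^n$th root. Writing $[q]$ for the coordinatewise $q$th power, we have
\begin{equation}\label{eq:back}
\ell_n=\Phi(a_n)\,\ell_{n+1}^{[q]} .
\end{equation}
No $\ell_n$ is stable under the fiber of $\bG$ at $a_n$.

Choose a normal projective model of $K/\Om$ with a finite surjection onto a projective space, and measure degrees of divisors by pushforward. The height of the line through $(f_1,\dots,f_h)$ is the degree of $-\min_j\operatorname{div}(f_j)$. Up to a common factor, the entries of $\Phi(a_n)^{-1}$ lie in a finite-dimensional $\Om$-subspace of $K$ independent of $n$. So \eqref{eq:back} gives
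\[
q\hgt(\ell_{n+1})\le\hgt(\ell_n)+O(1),
\]
and the heights are bounded. An effective divisor is dominated by the pullback of its pushforward. Hence there is a finite-dimensional $\Om$-subspace $\Lambda\subset K$ such that each $\ell_n$ has a generator $b_n\in\Lambda^h$.

\emph{Step 2: a generic line.} The $a_n$ are Zariski dense in $X^I_\Om$. Indeed, the closures of the tails of this sequence stabilize. The stable closure is preserved by the Frobenius of $\Om$, so it is defined over $k$, and it contains a point over the generic point. Let $Z$ be a component of the closure of $\{(a_n,[b_n])\}$ in $X^I_\Om\times\mathbb P(\Lambda^h)$ that surjects onto $X^I_\Om$. Its generic point gives a line $\ell_\infty$ over $\Frac(K\ot_\Om\Om(Z))$, which is not stable under $\bG$.

Put $\Phi_j=\Phi\,\tau(\Phi)\cdots\tau^{j-1}(\Phi)$. By \eqref{eq:back}, the line $\Phi_j(a_n)^{-1}\ell_n$ is defined over $K^{q^j}$. Equivalently, its two pullbacks to $K\ot_{K^{q^j}}K$ agree. This is a system of polynomial equations in $(a_n,b_n)$, so it holds at the generic point of $Z$. Thus
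\begin{equation}\label{eq:desc}
\Phi_j^{-1}\ell_\infty\text{ is defined over }\Frac(K^{q^j}\ot_\Om\Om(Z))\text{ for all }j.
\end{equation}

\emph{Step 3: expansion at $v$.} Choose a closed point of $Z$ all of whose coordinates in $X$ lie over $v$. The normalized blow-up of $Z$ there has a smooth closed point on its exceptional divisor. Send local coordinates at that point to algebraically independent elements of $\pi\Om[[\pi]]$. This embeds $\Om(Z)$ in $\Om((\pi))$, and gives embeddings $\iota_i:F_v\to\Om((\pi))$ as in Proposition \ref{p:dense}.

Let $\Upsilon\in G(F_v\widehat\ot K^{\sep})$ be the $\ph$-invariant section, so that $\Upsilon=\Phi_j\tau^j(\Upsilon)$. Using the $\iota_i$ we view it in $\bG(K^{\sep}((\pi)))$. By \eqref{eq:desc}, the line
\[
\Upsilon^{-1}\ell_\infty=\tau^j(\Upsilon)^{-1}\Phi_j^{-1}\ell_\infty
\]
is defined over $(K^{\sep})^{q^j}((\pi))$ for every $j$, hence over $\Om((\pi))$. An element $g\in\Gal_K$ fixes $\ell_\infty$ and sends $\Upsilon$ to $\Upsilon\rho(g)$. So $\rho(\Gal_K)$ stabilizes $\Upsilon^{-1}\ell_\infty$. By Proposition \ref{p:dense} so does $\bG$, a contradiction.
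\end{proof}

\section{Two Ax--Schanuel theorems}\label{s:AS}

\subsection{The cocycle}
Fix a germ. Let $\mathbf m=(m_i)$ be nonnegative integers, and let $\GG=\prod_iL^+_{m_i}G$. Let $B\subset M$ be a field containing $\Om$ and all $t_i$ with $m_i>0$. Choose $K\subset M$ finitely generated over $B$, containing $L$, over which each $w_i\bmod z^{m_i}$ is defined.

Let $\Delta$ and $A_K$ be the completions of $K\ot_BK$ and $M\ot_BK$ at the kernel of multiplication, and put $\frW=\Spec A_K$. Over an algebraic closure of $M$, the reduced scheme underlying $\frW$ is the formal germ of a variety at a smooth point. So $\frW$ is irreducible of dimension $\trdeg_BK$.

Let $p_0,p_1:K\to\Delta$ be the two maps. Identifying the two pullbacks of $\cE^{(1)}$ by transport, define $\gamma\in\GG(\Delta)$ by $p_1^*w=p_0^*w\cdot\gamma$. It equals $1$ on the diagonal and satisfies
\begin{equation}\label{eq:cocycle}
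\gamma(y_0,y_2)=\gamma(y_0,y_1)\,\gamma(y_1,y_2).
\end{equation}
Formal coordinates on $G$ at $1$ give formal coordinates $u=(u_{i,n})_{n<m_i}$ on $\GG$, where each $u_{i,n}$ is a vector of length $\dim G$. We write $u_i(z)=\sum_nu_{i,n}z^n$. Then $\gamma$ gives a map $\frW\to\Spec M[[u]]$, again denoted by $\gamma$. Let $J_B(\mathbf m)$ be its scheme-theoretic image. It is irreducible. It does not depend on $K$, since enlarging $K$ gives a faithfully flat extension of $A_K$. We call it \emph{full} if it equals $\Spec M[[u]]$.

\begin{lemma}\label{l:dim}
\begin{enumerate}
\item $\dim J_B(\mathbf m)=\trdeg_BK-\dim\gamma^{-1}(1)$.
\item If $\mathbf m'\le\mathbf m$, then the fiber of $J_B(\mathbf m)\to J_B(\mathbf m')$ over $1$ has dimension $\dim J_B(\mathbf m)-\dim J_B(\mathbf m')$.
\item If $B\subset B'\subset M$, then
\[
0\le\dim J_B(\mathbf m)-\dim J_{B'}(\mathbf m)\le\trdeg_BK-\trdeg_{B'}B'K.
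\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f=\dim\gamma^{-1}(1)$. We claim that
\begin{equation}\label{eq:equi}
\dim\gamma^{-1}(\Sigma)=\dim\Sigma+f
\end{equation}
for every nonempty closed $\Sigma\subset J_B(\mathbf m)$. Let $T\subset\frW$ be cut out by $f$ elements that restrict to a system of parameters on $\gamma^{-1}(1)$. Then $T$ is finite over $\Spec M[[u]]$, and $\dim T\ge\dim\frW-f$.

For a nonempty closed subscheme $T'\subset T$, let $P(T')$ be the fiber product of $T'$ and $\frW$ over $\Spec M[[u]]$. It is finite over $\frW$. By \eqref{eq:cocycle}, its ring of functions is
\[
\cO(T')\,\widehat\ot_K\,\Delta/(\gamma=1).
\]
This ring is flat over $\cO(T')$ with closed fiber $\gamma^{-1}(1)$, so $\dim P(T')=\dim T'+f$. In particular $P(T)\to\frW$ is surjective, because $\frW$ is irreducible. Hence $T\to J_B(\mathbf m)$ is surjective. For $T'=T\cap\gamma^{-1}(\Sigma)$, the maps $T'\to\Sigma$ and $P(T')\to\gamma^{-1}(\Sigma)$ are now finite and surjective. This proves \eqref{eq:equi}.

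Taking $\Sigma=J_B(\mathbf m)$ gives (1). Taking $\Sigma$ to be the fiber in (2), and using (1) for both $\mathbf m$ and $\mathbf m'$, gives (2). The scheme $\frW$ for $(B',B'K)$ is a closed subscheme of the one for $(B,K)$, compatibly with $\gamma$. Together with (1) this gives (3).
\end{proof}

Fix $e\geq1$ such that $G[[z]]$ acts on each $\Gr^{\mu_i}$ through $L_e^+G$. Take all $m_i=e$ and $K$ minimal. The frames with a given period form a torsor under its stabilizer, so
\[
\trdeg_BK\le\trdeg_BBL(\xi)+\dim\GG-\dim\Gr^\mu.
\]
If $J_B(e,\dots,e)$ is full, Lemma \ref{l:dim}(1) therefore gives
\begin{equation}\label{eq:trdeg}
\trdeg_BBL(\xi)\ge\dim\Gr^\mu+\dim\gamma^{-1}(1).
\end{equation}

A germ is an \emph{immersion} if the linear terms of elements of $L$ span $\Om s_1+\dots+\Om s_d$.

\begin{theorem}[Fixed legs]\label{th:fixed}
Suppose the germ moves every factor.
\begin{enumerate}
\item If $\mathbf m$ is supported on the constant legs, then $J_\Om(\mathbf m)$ is full.
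\item If all legs are constant and the germ is an immersion, then
\[
\trdeg_\Om\Om L(\xi)\ge\dim\Gr^\mu+d .
\]
\end{enumerate}
\end{theorem}
\begin{proof}
(1) We may assume that the nonzero $m_i$ are all equal. As $\Om$ is perfect, $A_K$ is regular, so the ideal $\frb\subset M[[u]]$ of $J_\Om(\mathbf m)$ is prime. Apply the Taylor map modulo a power of $\ep$ to both factors of $M\ot_\Om K$, enlarging $K$ in the target. Since the frames are horizontal and the legs in question are constant, this fixes $\gamma$. So $\frb$ is stable under all Hasse derivatives acting on coefficients. A subspace of $M^n$ with this property is defined over $\Om$, as its reduced echelon basis shows. Applying this modulo powers of $(u)$, we see that $\frb$ is generated by the prime ideal $\frb\cap\Om[[u]]$. Let $J$ be the formal subscheme of $\GG$ defined by this ideal.

Since $\Delta\subset A_K$, the cocycle $\gamma\in\GG(\Delta)$ takes values in $J$. By \eqref{eq:cocycle}, so does the map $(y_1,y_2)\mapsto\gamma(y_1)^{-1}\gamma(y_2)$ on the completed product $\frW\widehat\times_M\frW$. The map $M[[u]]/\frb\to A_K$ is an injection of linearly compact vector spaces, so its completed tensor square is injective. Hence $J^{-1}J\subset J$, and $J$ is a formal subgroup. It is reduced over a perfect field, so it is smooth. By Proposition \ref{p:noreduction}, its Zariski closure is $\GG$.

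The normalizer of $J$ is a closed subgroup scheme of $\GG$ containing $J$, so $J$ is normal. Then $J$ acts trivially on $\Lie\GG/\Lie J$, and by density so does $\GG$. But $\Lie\GG$ has no nonzero trivial quotient, by (H2). So $\Lie J=\Lie\GG$, which proves (1).

(2) The Taylor map gives a surjection $A_K\to M[[\ep_1,\dots,\ep_d]]$. It sends $\gamma$ to $1$ because the frames are horizontal. So $\dim\gamma^{-1}(1)\ge d$, and \eqref{eq:trdeg} applies.
\end{proof}

\begin{theorem}[Moving legs]\label{th:moving}
Consider a germ with $d=r$ such that $t_i\in\Om[[s_i]]\setminus\Om$ for every $i$. Let $C\subset M$ be the compositum of the fields $C_i=\Om((s_i))$. Then
\[
\trdeg_CCL(\xi)\ge\dim\Gr^\mu .
\]
\end{theorem}
\begin{proof}
By \eqref{eq:trdeg} it suffices to show that $J_C(e,\dots,e)$ is full. Suppose not. Choose a minimal set $I$ of legs such that $J_C$ is not full for the tuple equal to $e$ on $I$ and to $0$ elsewhere. Fix $i\in I$. Write $(m;m')$ for the tuple with entry $m$ at $i$, entries $m'$ on $I\setminus\{i\}$, and $0$ elsewhere.

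Let $B$ be generated over $C_i$ by finitely many elements of $\bigcup_{j\ne i}C_j$, including the $t_j$. Take enough of them that $L(w\bmod z^e)$ has the same transcendence degree over $B$ as over $C$. By Lemma \ref{l:dim}(3), $J_B(0;e)$ is full and $J_B(e;e)$ is not. For $m\ge e$, let
\[
\Sigma_m\subset\Spec M[[u_{i,0},\dots,u_{i,m-1}]]
\]
be the fiber of $J_B(m;e)\to J_B(0;e)$ over $1$. We show that the codimension of $\Sigma_m$ is bounded, and then that it cannot be.

\emph{Step 1: the codimension is bounded.} Regard the germ as a map from $L$ to $\ov{C_i}[[s_j:j\ne i]]$. The frames remain horizontal. For this new germ $x_i$ is constant and the other legs are not, so by (H1) it moves every factor. Any equation of $J_{C_i}(m;0)$ gives an equation for the new germ over $\ov{C_i}$. So Theorem \ref{th:fixed}(1) shows that $J_{C_i}(m;0)$ is full. By parts (2) and (3) of Lemma \ref{l:dim},
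\begin{equation}\label{eq:bounded}
\dim\Sigma_m\ge\dim J_B(m;0)-\dim J_B(0;e)\ge m\dim G-c,
\end{equation}
where $c=\trdeg_{C_i}B+\dim J_B(0;e)$ does not depend on $m$.

\emph{Step 2: one equation gives infinitely many.} By Lemma \ref{l:dim}(2), $\Sigma_e$ has positive codimension. So there is an equation $Q$ of $J_B(e;e)$ that remains nonzero after setting $u_j=0$ for $j\ne i$. Let $f\in M[u_{i,0},\dots,u_{i,e-1}]$ be the lowest homogeneous part of the resulting series.

Let $\Theta:M\to M[[\ep]]$ be the Taylor map in the single variable $s_i$. It sends $B$ into $B[[\ep]]$ and fixes $t_j$ for $j\neq i$. The series $\eta=\Theta(t_i)-t_i\in\ep M[[\ep]]$ is nonzero. Modulo any power of $\ep$, the map $\Theta\ot\Theta$ sends $A_K$ to $A_{K'}[\ep]$ for a large enough $K'$. It takes $\gamma$ to the cocycle of the frames $\Theta^*w$. These are the transports of $w$, so by transitivity their cocycle is again $\gamma$. At $x_i$, however, it is now expanded in the coordinate $t-\Theta(t_i)$. Thus $\Theta\ot\Theta$ acts on the coordinates of $\gamma$ by
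\[
u_i(z)\mapsto u_i(z+\eta),\qquad u_j(z)\mapsto u_j(z)\quad(j\ne i).
\]
Apply this substitution to $Q$, and apply $\Theta$ to its coefficients. For $n\le m-e$, the coefficient of $\ep^n$ in the result is an equation of $J_B(m;e)$.

Let $f^\Theta$ be obtained by applying $\Theta$ to the coefficients of $f$, and define polynomials $f_n$ by
\[
f^\Theta\bigl(u_i(z+\eta)\bmod z^e\bigr)=\sum_{n\ge0}f_n(u_{i,0},\dots,u_{i,e+n-1})\,\ep^n .
\]
Since the substitution is linear, $f_0,\dots,f_{m-e}$ vanish on the tangent cone of $\Sigma_m$.

\emph{Step 3: a contradiction.} Let $Z_n\subset\ov M[z]^{\dim G}$ be the zero set of $f_0,\dots,f_n$. It is defined by conditions on finitely many coefficients. By \eqref{eq:bounded} it has a component of codimension at most $c$. The least codimension of a component is therefore eventually constant in $n$. From then on, each component of $Z_{n+1}$ of least codimension is a component of $Z_n$. So one such component lies in every $Z_n$. In particular, every $Z_n$ contains a fixed coset
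\[
u^0+z^b\,\ov M[z]^{\dim G}.
\]
The elements $(z+\eta)^b,\dots,(z+\eta)^{b+e-1}$ form a basis of $\ov M((\ep))[z]/z^e$, because $\eta\ne0$. Hence the image of this coset under $u_i\mapsto u_i(z+\eta)\bmod z^e$ is Zariski dense over $\ov M((\ep))$. The polynomial $f^\Theta$ vanishes on this image, so $f=0$. This is a contradiction.
\end{proof}

\section{Unlikely intersections}\label{s:proofs}

\subsection{Proof of Theorem \ref{th:main}}
We use induction on the number of factors. If there are none, then $\dim\Sht=0$ and nothing is atypical.

Suppose the atypical subvarieties are dense. Then for some $d$ and $\delta$ with $d>\dim V+\delta-\dim\Sht$, the subvarieties of dimension $d$ lying in special cycles of dimension $\delta$ are dense in $V$. We shall reach a contradiction by proving
\begin{equation}\label{eq:goal}
\dim V+\delta\ge\dim\Gr^\mu+d .
\end{equation}

Replace $V$ by a smooth irreducible affine scheme, \'etale over it, on which frames exist. Let $V_0$ be a model over $\ka_0$, with function field $L$. Since $\ka$ is countable, we can choose such subvarieties $Y_n$ and general points $y_n\in Y_n(\ka)$ so that each proper closed subset of $V$ contains only finitely many $y_n$. Fix a nonprincipal ultrafilter on the set of indices $n$. Any invariant taking finitely many values may be assumed independent of $n$.

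\emph{Step 1: formal families.} We construct maps $\cO(V_0)\to\ka[[s]]$ centered at $y_n$ that lift to the stacks $\Sht(\cW_n,O_n)$ defining the special cycles.

If $d>0$, take a reduced component of the pullback of \eqref{eq:forget} that dominates $Y_n$ and maps to the component defining the special cycle. It is smooth at a point above $y_n$, because $y_n$ is general. Its completion there gives an immersion in $d$ variables, with constant legs.

If $d=0$, put $\ka^{(h)}=(k(X^r)^{\sep})^{1/p^h}$. Let $h_n$ be minimal such that $\ka^{(h_n)}$ contains $\ka_0$ and the coordinates of $y_n$. This field is separably closed and \eqref{eq:forget} is unramified, so the section $\sigma$ at $y_n$ is also defined over it. Compose with the Taylor map
\[
\ka^{(h_n)}\to\ka[[s_1,\dots,s_r]],\qquad t_i^{1/p^{h_n}}\mapsto t_i^{1/p^{h_n}}+s_i .
\]
Along the ultrafilter, $h_n$ is either constant or tends to infinity. Suppose it tends to infinity. Then $\ka_0$ is constant to higher and higher order. By minimality, some coordinate of $y_n$ is not a $p$th power in $\ka^{(h_n)}$, so its expansion has a nonzero linear term in some $s_i$. In this case we keep that variable and set the others to zero.

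\emph{Step 2: passage to the limit.} Apply Lemma \ref{l:special} to each family. The number of roots $\alpha$ in \eqref{eq:cell} and the weights $\langle\alpha,\mu_i\rangle$ may be assumed independent of $n$. Each $U_\alpha$ is a $\mu_i$-equivariant map to the unipotent subgroup of $G$ on which $\mu_i$ has positive weights. So it is given by polynomials of bounded degree.

Let $\Om$ be the ultrapower of $\ka$. Take coefficientwise ultralimits of the families, the frames, the $U_\alpha$ and the $c_\alpha$. By the choice of the $y_n$, the center of the limit family lies over the generic point of $V$, so we get a map $L\to\Om[[s]]$. Modulo fixed powers of $s$ and $z$, horizontality and \eqref{eq:cell} are polynomial identities independent of $n$, so they hold in the limit. We have obtained a germ whose period has the form \eqref{eq:cell}, with $\delta$ parameters, where the $U_\alpha$ at $x_i$ have coefficients in $\Om[[t-a_i]]$.

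\emph{Step 3: the case $d=0$ with $h_n$ constant.} Here $t_i=a_i+s_i^{p^h}$, and Theorem \ref{th:moving} applies. We have $\Om[[t-a_i]]\subset C_i[[z]]$. So \eqref{eq:cell} exhibits $\xi$ as a value of a morphism $\mathbb A^\delta\to\Gr^\mu$ defined over $C$, and $\trdeg_CC(\xi)\le\delta$. Also $\trdeg_CCL\le\dim V$, as $\ka_0$ is algebraic over $C$. This gives \eqref{eq:goal}.

\emph{Step 4: the remaining cases.} Now the germ is an immersion in $d'=\max(d,1)$ variables, and all legs are constant. Write $G^{\ad}=G'\times G''$, where $G'$ is the product of the factors moved by the germ. Decompose $\Gr^\mu=\Gr'\times\Gr''$ and $\xi=(\xi',\xi'')$ accordingly. By Lemma \ref{l:local}, $G'$ is nontrivial.

Extend $G\to G''$ to a map $\cG\to\cG''$ of smooth affine group schemes with connected fibers. To do so, take a $\cG$-stable lattice in a faithful representation of $G''$, and let $\cG''$ be the identity component of the group smoothening \cite[\S7.1]{BLR} of the closure of $G''$. Let $V''$ be a dense subvariety of the closure of the image of $V$ in $\Sht_{\cG''}$. It is Hodge generic. Since $\xi''$ is constant, Lemma \ref{l:local} shows that the germ lies in a geometric generic fiber of $V$ over $V''$. Hence
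\begin{equation}\label{eq:a}
\trdeg_\Om\Om L\le\dim V-\dim V''.
\end{equation}

The image of $y_n$ lies on a special cycle whose group $H''$ is the image of the group $H$ of the given cycle. Let $\delta''$ be its dimension. Each root $\alpha''$ of $H''$ pulls back to $p^b\alpha$ for a unique root $\alpha$ of $H$ and some $b\ge0$. If $\langle\alpha,\mu_i\rangle>0$, then (H3) forces $b=0$. So each root group in \eqref{eq:cell} maps either trivially to $G''$ or isomorphically onto a root group of $H''$. It follows that the map $\mathbb A^\delta\to\Gr''$ given by \eqref{eq:cell} is a projection onto $\mathbb A^{\delta''}$ followed by an injection. This property passes to the ultralimit. Since $\xi''$ is constant,
\begin{equation}\label{eq:b}
\trdeg_\Om\Om(\xi')\le\delta-\delta''.
\end{equation}
Theorem \ref{th:fixed}(2) for $G'$, together with \eqref{eq:a} and \eqref{eq:b}, gives
\[
(\dim V-\dim V'')+(\delta-\delta'')\ge\dim\Gr'+d'.
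\]
The images of the $y_n$ are dense in $V''$. By induction they are not all atypical, so $\dim V''+\delta''\ge\dim\Gr''$. Adding the two inequalities proves \eqref{eq:goal}. \qed

\subsection{Proof of Corollary \ref{c:main}}
Part (1) is the case $\dim V=1$ of the theorem. For (2) we use a product construction familiar from Shimura varieties; see \cite{P2,Orr}.

Suppose the Hecke orbit is dense in a subvariety $V$ with $0<\dim V<\dim\Sht$. Then $V$ has a smooth point that is Hodge generic, so $V$ is Hodge generic. Apply Proposition \ref{p:dense} to the completion of $V$ at a geometric generic point, which moves the unique factor by Lemma \ref{l:local}. It shows that the geometric monodromy of $V$ is dense in $G^{\ad}$. Hence $V\times\{y\}$ is Hodge generic for $G\times G$.

For $y'$ in the Hecke orbit, $(y',y)$ lies on a special cycle for the homogeneous space $O=G$ of $G\times G$. This cycle has codimension $\dim\Sht>\dim V$. So the points $(y',y)$ with $y'\in V$ are atypical and dense, contrary to Theorem \ref{th:main}. \qed

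\subsection{Proof of Theorem \ref{th:D}}
We first show that every subvariety $Y$ becomes Hodge generic in a smaller moduli stack of the same kind. This parallels Pink's determination of monodromy for Drinfeld modules \cite{P1}.

\emph{Step 1: endomorphisms.} View a Shtuka as a locally free right $\cD$-module of rank one. Let $N$ be its $\tau$-module over the field $L$ attached to $Y$, enlarged so that $\rho$ lands in $H_Y$. It is \'etale at every closed point of $X$. If $N$ has a $D$-stable submodule of dimension $nl$, then the Tate modules of this submodule show that every local index of $D$ divides $l$. So $n\mid l$. Thus $N$ is simple as a $\tau$-module with $D$-action. It is semisimple as a $\tau$-module, since its socle is $D$-stable.

The $D$-linear endomorphisms of $N$ form a division algebra $F_Y$. By Lemma \ref{l:reg} it acts on the quotient of the two lattices at $x_1$, which is a simple $M_n(\ov L)$-module. So $F_Y$ is a field, say of degree $f$ over $F$. As $\tau$ permutes the factors of $F_Y\ot_FF_L$ transitively, $N$ is free of rank $n^2/f$ over this ring. Looking again at Tate modules, we see that $m=n/f$ is an integer divisible by all local indices of $D\ot F_Y$. Hence $F_Y/F$ is separable, and $D\ot F_Y=M_f(D')$ with $D'$ of degree $m$.

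\emph{Step 2: a smaller moduli stack.} Choose a maximal order $\cD'$ in $D'$, and let $\cH$ be its unit group, viewed as a group scheme over $X$. Its geometric generic fiber is $\GL_m^f$. A rank one idempotent of $M_f(F_Y)$ cuts out of $N$ a $\tau$-module that is free of rank one over $D'\ot_FF_L$. The image of $\cE$ generates a $\cD'$-lattice in it, on which $\ph$ is an isomorphism away from the legs. The Tate modules of this lattice are free, because $\cD'$ is maximal. So the lattice is an $\cH$-Shtuka.

We obtain a map from a finite cover of a dense open subset of $Y$ to a moduli stack $\Sht_\cH$ of dimension $r(m-1)$. Near the legs, $\cE$ is recovered from the $\cH$-Shtuka by Morita equivalence. So the period of $\cE$ is constant along the fibers, and the map is quasi-finite by Lemma \ref{l:local}. After shrinking, its image is a subvariety $Y'$ with the same dimension and the same monodromy group as $Y$.

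\emph{Step 3: the monodromy group.} By Theorem \ref{th:Tate} and the separability of $F_Y$, the group $H_Y$ acts irreducibly on each of the $f$ standard representations of $\GL_m^f$. In particular it is reductive. Apply Lemmas \ref{l:closure} and \ref{l:special} to $Y'$. They show that $H_Y$ is geometrically the stabilizer of a homogeneous space $O$ defined over $F$, and that it contains a cocharacter $\lambda=(1,0,\dots,0)$ of one factor $\GL_m$.

The unipotent subgroup of $H_Y$ on which $\lambda$ has negative weight is a $\lambda$-stable subgroup of $\GG_a^{m-1}$, hence a linear subspace. By irreducibility, the orbit of the weight one line under this subgroup spans the standard representation. So the subgroup is all of $\GG_a^{m-1}$. The dual argument applies to positive weights. Therefore $H_Y$ contains this factor $\GL_m$. The factors acting trivially on $O$ form a Galois stable set, so $H_Y=\GL_m^f$ geometrically. Thus $Y'$ is Hodge generic.

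A connected reductive subgroup of $\GL_n$ containing $\GL_m^f$ is a Levi subgroup whose blocks have size at least $m$. Writing $m(Y)=m$, Lemmas \ref{l:closure} and \ref{l:special}(2) now give
\[
\df(Y)=r(m(Y)-1)-\dim Y .
\]

\emph{Step 4: conclusion.} We claim that for any subvariety $Z$, the closed subvarieties $Y\subset Z$ with $\df(Y)<\df(Z)$ are not dense in $Z$. This is clear if $m(Z)=1$, since then $Z$ is a point. Otherwise form $Z'\subset\Sht_\cH$ as in Step 2. The hypotheses of \S\ref{ss:hyp} hold for $\cH$, and $\df(Z)=\dim\Sht_\cH-\dim Z'$.

Each $Y$ meeting a suitable dense open subset of $Z$ gives a closed subvariety of $Z'$ with the same dimension and the same monodromy group. By Lemma \ref{l:closure}, this subvariety lies in a special cycle of $\Sht_\cH$ of dimension $r(m(Y)-1)$. If $\df(Y)<\df(Z)$, it is therefore atypical in $Z'$. The claim follows from Theorem \ref{th:main}.

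Finally, let $Z$ be an irreducible component of the closure of the union of all closed subvarieties of $V$ of defect at most $c$. Such subvarieties are dense in $Z$, so the claim gives $\df(Z)\le c$. These finitely many components are thus the maximal closed subvarieties of $V$ of defect at most $c$. \qed

\end{document}
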